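# Komlós–Major–Tusnády approximation for interacting particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorem of Komlós, Major and Tusnády couples a random walk with a Wiener process up to a logarithmic error. We prove a result of this kind for strongly dependent space–time systems whose limit is not Gaussian. Consider a stationary gradient exclusion process on $\mathbb Z$ with speed change and small asymmetry $\gamma$. Its height function can be coupled with the solution of the Kardar–Parisi–Zhang (KPZ) equation so that, in a space–time box of side $n$, the two differ at time $t$ by at most $(1+\gamma^4t)(\log n)^C$. No integrability is assumed. This gives the rate of convergence to the KPZ equation, optimal up to the power of the logarithm. It also gives the Baik–Rains limit law for nonintegrable models in a polynomial range of asymmetries. For $\gamma=0$ we approximate the current almost surely, with polylogarithmic error, by a fractional Brownian motion.

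## 1. Introduction

Let $S_n$ be a sum of $n$ i.i.d. random variables with mean $0$, variance $1$ and a finite exponential moment. Komlós, Major and Tusnády (1975, 1976) constructed a Wiener process $\mathbb B$ such that
$$S_n=\mathbb B(n)+O(\log n)\qquad\text{a.s.}\tag{1.1}$$
Unless the summands are normal, the error cannot be reduced.

For dependent summands, embedding methods stop at the error $n^{1/4}$. Berkes, Liu and Wu (2014) passed this barrier. They obtained the optimal error $o(n^{1/p})$ for functions of Bernoulli shifts with $p>2$ moments. Sharp or nearly sharp rates have since been found for geometrically ergodic Markov chains [Merlevède and Rio (2015)], quickly mixing dynamical systems [Cuny et al. (2020)] and multiple time series [Karmakar and Wu (2020)]. There are also strong approximations for random fields [Bonnerjee and Karmakar (2026)] and fast–slow systems [Friz and Kifer (2024)]. All this work assumes short-range dependence. Linear processes with long memory can be treated by coupling their innovations [Wang, Lin and Gulati (2003)], but this device is not available when the memory comes from a nonlinear interaction.

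The basic examples of such memory are particle systems with a conservation law. We consider the following class. A configuration is $\eta\in\{0,1\}^{\mathbb Z}$, and $\tau_xf(\eta)=f(\eta(\cdot+x))$. A function is *local* if it depends on finitely many sites. Let $c>0$ be a local function which does not depend on $\eta(0),\eta(1)$, and put $c_x=\tau_xc$. For $|\gamma|\le1$, particles cross the bond $x$, which joins $x$ and $x+1$, to the right and to the left at the rates
$$r_x^+=(1+\gamma)c_x\,\eta(x)(1-\eta(x+1)),\qquad r_x^-=(1-\gamma)c_x\,\eta(x+1)(1-\eta(x)).\tag{1.2}$$
We assume the *gradient condition*: for some local function $\phi$,
$$c(\eta)\,(\eta(0)-\eta(1))=\phi-\tau_1\phi.\tag{1.3}$$
Then the Bernoulli product measure $\nu_u$ of each density $u$ is invariant, and the stationary process run backwards is the process with asymmetry $-\gamma$. Indeed, the formal adjoint of the generator differs from the generator for $-\gamma$ by $-2\gamma\sum_xc_x(\eta(x)-\eta(x+1))$, and this sum telescopes.

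Fix $0<\rho<1$, start the process $(\eta_t)$ from $\nu_\rho$, and put $\bar\eta=\eta-\rho$. Let $J_x(t)$ be the net number of particles that have crossed the bond $x$ to the right by time $t$. The *height function* is defined by
$$h(t,0)=J_0(t),\qquad h(t,x-1)-h(t,x)=\bar\eta_t(x),\tag{1.4}$$
and $h(t,x)=h(t,\lfloor x\rfloor)$ for real $x$. Thus $h(t,x)=h(0,x)+J_x(t)$. For fixed $t$ the height function is a random walk, to which (1.1) applies. For fixed $x$ it is the partial sum process of a stationary sequence whose correlations decay slowly.

The weak limit theory of $h$ is well developed. For $c\equiv1$ and $\gamma\to0$, Bertini and Giacomin (1997) proved convergence to the KPZ equation, using the exact transformation of Gärtner (1988). For general gradient models, Gonçalves and Jara (2014) showed that all limit points are energy solutions, and Gubinelli and Perkowski (2018) proved that these are unique. Dembo and Tsai (2016) and Yang (2023) used approximate versions of Gärtner's transformation for other nonintegrable models. These theorems give no rate of convergence. For $c\equiv1$ and $\gamma=0$, Peligrad and Sethuraman (2008) proved weak convergence of the current to a fractional Brownian motion, and Gess and Konarovskyi (2024) obtained rates for smooth functionals of the density field. We know of no analogue of (1.1) even in that case.

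Here we prove such an analogue for the whole class (1.2)–(1.3), jointly in space and time. The coupling is built one unit of time after another, by a strong approximation in the *space* variable. The errors made at different times are then martingale differences, and the heat kernel damps them just enough for their total to be polylogarithmic. Because the coupling is adapted in time, it can be carried through the nonlinear equation.

Within a unit of time we use the blocking scheme of Berkes, Liu and Wu (2014), with its two applications of Sakhanenko's theorem. For the drift we use the multiscale replacement of Gonçalves and Jara (2014) and Gonçalves, Jara and Simon (2017), together with the forward–backward martingales of Lyons and Zheng (1988). Replacement estimates with an exponential weight appear, in the continuum, in Funaki and Quastel (2015) and Gubinelli and Perkowski (2018).

Section 2 states the results and Section 3 proves them. Four lemmas used in the proof are collected in Section 4.

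## 2. Main results

Write $\mathsf E_u$ for expectation under $\nu_u$. Put $D(u)=\mathsf E_uc$ and $j(u)=2\gamma u(1-u)D(u)$, so that $j(u)$ is the mean current at density $u$. Define
$$\chi=\rho(1-\rho),\quad D=D(\rho),\quad\sigma^2=2\chi D,\quad v=j'(\rho),\quad\lambda=\frac{j''(\rho)}{2D},\quad\kappa=j(\rho)+\frac{D\chi^2\lambda^3}{12}.$$
Let $W$ be a space–time white noise. The KPZ equation reads formally
$$\partial_tH=D\partial_x^2H-v\partial_xH+D\lambda\,[(\partial_xH)^2-\infty]+\kappa+\sigma\dot W.$$
We use the Cole–Hopf solution, in a form that includes $\lambda=0$. Put $e_\mu(x)=(e^{\mu x}-1)/\mu$ and $e_0(x)=x$, and let $g_t$ be the $N(vt,2Dt)$ density. We call $H$ a solution from time $s$ on if $\mathcal U=e_\lambda(H-\kappa t)$ satisfies
$$\mathcal U(t,x)=g_{t-s}*\mathcal U(s,\cdot)(x)+\sigma\int_s^t\!\!\int g_{t-r}(x-z)\,(1+\lambda\,\mathcal U(r,z))\,W(dr,dz).\tag{2.1}$$

The following facts are standard [Walsh (1986), Mueller (1991), Bertini and Giacomin (1997)]. If $|\lambda|,|v|\le1$, $M\ge1$ and $\|\mathcal U(s,z)\|_2\le Me^{|z|}$, then (2.1) has a unique adapted solution with
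$$\|\mathcal U(t,z)\|_2\le CMe^{C(t-s)+|z|},\tag{2.2}$$
and this solution is continuous for $t>s$. For $\lambda\ne0$, the process $\mathcal Z=1+\lambda\,\mathcal U$ solves the multiplicative stochastic heat equation, which is linear and preserves order and strict positivity. The *stationary solution* starts from $H(0,\cdot)=\sqrt\chi\,\mathbb B$, where $\mathbb B$ is a two-sided Wiener process independent of $W$. The law of its spatial increments does not depend on time.

**Theorem 2.1.** *There is a constant $C$, depending only on $c$ and $\rho$, with the following property. Let $n\ge3$ and $|\gamma|\le(\log n)^{-C}$. Then $h$ and the stationary solution $H$ can be defined on one probability space so that, with probability at least $1-C\exp(-(\log n)^2/C)$,*
$$|h(t,x)-H(t,x)|\le(1+\gamma^4t)(\log n)^C\qquad\text{for all integers }0\le t\le n,\ |x|\le n.\tag{2.3}$$

The nonlinearity takes effect at times of order $\gamma^{-4}$, when the fluctuations of $h$ have size $1/|\gamma|$. Up to such times the error in (2.3) is polylogarithmic.

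No coupling can achieve an error $o(\log n)$. To see this, let $l=\lfloor\varepsilon\log n\rfloor$ with $\varepsilon$ small. With probability tending to one, some increment of $\sqrt\chi\,\mathbb B$ over $l$ steps in $[0,n]$ exceeds $3l$. The corresponding increment of $h(0,\cdot)$ is at most $l$, so the error is at least $l$.

**Corollary 2.1.** (i) *For $\gamma>0$ put*
$$h^\gamma(t,x)=\gamma\big[h(\gamma^{-4}t,\ \gamma^{-2}x+v\gamma^{-4}t)-j(\rho)\gamma^{-4}t\big],$$
*and define $H^\gamma$ from $H$ in the same way. The law of $H^\gamma$ does not depend on $\gamma$. There are couplings such that, on any fixed bounded set, with probability tending to one as $\gamma\to0$,*
$$|h^\gamma-H^\gamma|\le\gamma(\log1/\gamma)^C$$
*at all points of the rescaled lattice. The rate is optimal up to the value of $C$.*

(ii) *Suppose that $(u(1-u)D(u))''\neq0$ at $u=\rho$. Let $t\to\infty$ through the integers, and let $\gamma=\gamma_t$ satisfy $\gamma^4t\to\infty$ and $|\gamma|\le t^{-2/11-\varepsilon}$ for some $\varepsilon>0$. Then*
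$$\operatorname{sgn}(\lambda)\,\frac{h(t,vt)-j(\rho)t}{(|j''(\rho)|\chi^2t/2)^{1/3}}\Rightarrow F_0,$$
*where $F_0$ is the Baik–Rains distribution.*

*Proof.* Let $\mathcal K$ be the Cole–Hopf solution of $\partial_t\mathcal K=\frac12\partial_x^2\mathcal K+\frac12(\partial_x\mathcal K)^2+\dot W$ started from $\mathbb B$. For $\lambda\ne0$ put $\beta=2D\chi^2\lambda^4$. A change of variables in (2.1) gives, as processes,
$$\lambda[H(t,x+vt)-j(\rho)t]\stackrel{\mathcal D}=\mathcal K(\beta t,\lambda^2\chi x)+\beta t/24.$$
So the law of $H^\gamma$ does not depend on $\gamma$. For $\lambda=0$ this follows from the scaling of the linear equation. Part (i) is now (2.3) with $n=\lceil\gamma^{-5}\rceil$. The lower bound above, applied on an interval of length of order $\gamma^{-2}$, gives optimality.

Borodin et al. (2015) proved that $(\mathcal K(s,0)+s/24)/(s/2)^{1/3}\Rightarrow F_0$ as $s\to\infty$. This gives (ii) with $H$ in place of $h$. The difference $H(t,vt)-H(t,\lfloor vt\rfloor)$ is centered with variance at most $\chi$. The error in (2.3) with $n=t$, divided by $(|\gamma|t)^{1/3}$, is $O(|\gamma|^{11/3}t^{2/3}(\log t)^C)\to0$. ∎

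Part (ii) reaches a power of $t$ beyond the time scale of the KPZ equation. For results of this type for directed polymers, see Krishnan and Quastel (2018).

In the symmetric case one coupling serves for all times, exactly as in (1.1).

**Theorem 2.2.** *Let $\gamma=0$. The particle system can be defined together with a standard fractional Brownian motion $\mathbb B_{1/4}$ of Hurst index $1/4$ so that, for some $C$,*
$$J_0(n)=\big(2\chi\sqrt{D/\pi}\big)^{1/2}\,\mathbb B_{1/4}(n)+O((\log n)^C)\qquad\text{a.s.}$$

**Example 2.1.** For $c\equiv1$ we obtain the simple exclusion process, with $\phi=\eta(0)$, $D=1$ and $\lambda=-2\gamma$. At $\rho=1/2$ we have $\kappa=\gamma/2-\gamma^3/24$. Corollary 2.1(i) gives the rate in the stationary case of the Bertini–Giacomin theorem.

**Example 2.2.** Let $c=1+b(\eta(-1)+\eta(2))$ with $b>-1/2$. Then (1.3) holds with
$$\phi=\eta(0)+b[\eta(-1)\eta(0)+\eta(0)\eta(1)-\eta(-1)\eta(1)].$$
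Here $j''(\rho)=4\gamma(2b-1-6b\rho)$. Corollary 2.1(ii) applies whenever $2b-1\neq6b\rho$.

We have not tried to minimize the power of the logarithm. Stationarity and (1.3) are essential for our proof, and (2.3) gives no information for fixed $\gamma\neq0$.

## 3. Proof of Theorems 2.1 and 2.2

Sections 3.1–3.3 construct the white noise. Section 3.4 shows that the exponential of the height function nearly solves a heat equation. Section 3.5 compares it with the solution of (2.1) over a period $T$ slightly shorter than $\gamma^{-4}$, and Section 3.6 joins these periods. Theorem 2.2 is proved in Section 3.7.

Throughout, $n$ is large and $C$ denotes varying constants which depend only on $c$ and $\rho$. Put
$$K=\lceil\log n\rceil^4,\quad q=K^{1/2},\quad T=\min\{n,\lfloor\gamma^{-4}K^{-4A}\rfloor\},\quad\delta=T^{-1/4},\quad L=K\sqrt T.$$
The integer $A$ is a large constant, to be increased finitely many times. No constant $C$ before Section 3.6 depends on it. We assume $|\gamma|\le K^{-2A}$. Then
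$$|\gamma|\le K^{-A}\delta,\qquad\delta\le K^{-A},\qquad|v|+|\lambda|+|\kappa|\le C|\gamma|.\tag{3.1}$$

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $Ce^{-K/C}$. We write $X\preceq Y$ if $|X|\le K^CY$ w.o.p. The constants are uniform in all parameters, so any $n^C$ such statements hold simultaneously. By Markov's inequality, $\|X\|_K\le K^Cb$ implies $X\preceq b$. Fix $R\ge1$ such that $c$, $\phi$ and $\tau_1\phi$ depend only on sites in $(-R,R]$.

### 3.1. $m$-dependence approximation and blocking

Attach to each bond a Poisson clock of rate $2\max c$ with independent uniform marks. When a clock rings, its mark decides whether a jump is made, in accordance with (1.2). Let $\tilde N_x^\pm(t)$ be the number of right or left jumps across $x$ up to time $t$, minus $\int_0^tr_x^\pm ds$. These martingales have no common jumps. Put $M_x=\tilde N_x^+-\tilde N_x^-$.

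In the region $s,s'\le3n$, $|x|,|y|\le2n^4$ we have w.o.p.
$$|h(s,x)-h(s',y)|\le CK(1+|x-y|)^{1/2}\qquad\text{whenever }|s-s'|\le2.\tag{3.2}$$
Indeed, Hoeffding's inequality gives this at integer times, and w.o.p. no clock in the region rings more than $K$ times in a unit interval.

Let $m=4K$, and call $B_i=[2mi,2m(i+1))$ a *block*. Choose a power of two $n_1$ with $\sqrt T/2<2mn_1\le\sqrt T$. Divide the line into *windows* of $n_1$ consecutive blocks. If $B_i$ lies in the window whose first block is $B_{i_0}$, put
$$w_i=\exp\{\lambda[h(0,2mi)-h(0,2mi_0)]\}.$$
Let $\xi_x=M_x(1)$. Then $\mathsf E\xi_x\xi_y=\sigma^2\mathbf 1_{x=y}$.

**Proposition 3.1.** *Together with $\eta_0$ and the clocks in $(0,1]$, one can define a white noise $W$ on $(0,1]\times\mathbb R$, independent of $\eta_0$, such that for each window in $[-n^4,n^4]$,*
$$\max_{0\le l<n_1}\Big|\sum_{i=i_0}^{i_0+l}w_i\Big(\sum_{x\in B_i}\xi_x-\sigma W((0,1]\times B_i)\Big)\Big|\preceq1.\tag{3.3}$$

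The proof ends in Section 3.3. Let $\xi'_x$ be defined like $\xi_x$, for the dynamics in which all clocks at distance at least $K$ from $x$ are switched off. Then $\mathsf E(\xi'_x|\eta_0)=0$.

If $\xi'_x\ne\xi_x$, there is a chain of $l\ge K/C$ rings at increasing times in $(0,1]$, on bonds successively at most $2R$ apart, which ends within $2R$ of $x$. The expected number of such chains is at most $C^l/l!$. Hence $\xi'_x=\xi_x$ w.o.p., and $\|\xi'_x-\xi_x\|_2\le Ce^{-K/C}$.

Let $\omega_l$ denote the marked clocks of the bonds in $[lm-2K,lm+2K)$. Put
$$X_l=\sum_{lm\le x<(l+1)m}\xi'_x,\qquad Y_i=X_{2i}+X_{2i+1}.$$
Then $X_l$ is a function of $\eta_0,\omega_l,\omega_{l+1}$. It suffices to prove (3.3) with $Y_i$ in place of $\sum_{B_i}\xi_x$. Counting rings shows that $\|X_l\|_K\le CK$, even conditionally on $\eta_0$.

We need one property of the weights. By (3.1) and (3.2), w.o.p. $1/2\le w_i\le2$, and within a window $w_i^2-w_{i'}^2\preceq|\gamma||i-i'|^{1/2}$. Let $(\Delta_i)$ be stationary and 1-dependent, with $\|\Delta_0\|_K\le K^C$ and $|\mathsf E\Delta_0|\le1/n$. We claim that, for each dyadic interval $I$ of indices in a window,
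$$\sum_{i\in I}w_i^2\Delta_i\preceq|I|^{1/2}.\tag{3.4}$$
No independence between $(w_i)$ and $(\Delta_i)$ is assumed.

Put $\Delta(I)=\sum_I\Delta_i$. The Marcinkiewicz–Zygmund inequality, applied to the even and odd terms separately, gives $\Delta(I)\preceq|I|^{1/2}$. Let $I_+$ denote the right half of $I$. Then
$$\sum_{i\in I}w_i^2\Delta_i=w^2_{\min I}\Delta(I)+\sum_{I'}\big(w^2_{\min I'_+}-w^2_{\min I'}\big)\Delta(I'_+),$$
where $I'$ runs over the dyadic subintervals of $I$ with $|I'|\ge2$. The term for $I'$ is $\preceq|\gamma||I'|$. There are at most $K$ dyadic levels and $|\gamma|\sqrt{n_1}\le1$, so (3.4) follows.

### 3.2. Conditional Gaussian approximation

Let $\mathcal G$ be generated by $\eta_0$ and all the $\omega_{2i}$. Given $\mathcal G$, the $Y_i$ are independent. Their conditional variances $V_i$ form a stationary 1-dependent sequence. Put $\bar V=\mathsf EV_0\le CK^2$.

To bound $\bar V$ from below, let $Q$ be the sum of $\xi'_x$ over $m-K\le x<m+K$. It depends only on $\eta_0$ and $\omega_1$, so $\mathsf E(Q|\mathcal G)=0$. Hence $\mathsf EQ^2$ and $\mathsf E[Q(Y_0-\mathsf E(Y_0|\mathcal G))]=\mathsf EQY_0$ both equal $2K\sigma^2+o(1)$. The Cauchy–Schwarz inequality gives $\bar V\ge1$.

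In each window we apply Lemma 4.1, conditionally on $\mathcal G$, to the variables $w_i(Y_i-\mathsf E(Y_i|\mathcal G))$, with $s_i=w_i\bar V^{1/2}$. Its hypotheses hold w.o.p., by (3.4) with $\Delta_i=V_i-\bar V$. We use independent auxiliary randomness in different windows. This gives i.i.d. standard normal variables $\zeta_i$, independent of $\mathcal G$, such that
$$\max_l\Big|\sum_{i=i_0}^{i_0+l}w_i\big(Y_i-\mathsf E(Y_i|\mathcal G)-\bar V^{1/2}\zeta_i\big)\Big|\preceq1.\tag{3.5}$$

### 3.3. Unconditional Gaussian approximation

Write $\mathsf E(Y_i|\mathcal G)=\Lambda_i^-+\Lambda_i^+$. Here $\Lambda_i^-=\mathsf E(X_{2i}|\mathcal G)$ depends on $(\eta_0,\omega_{2i})$, and $\Lambda_i^+=\mathsf E(X_{2i+1}|\mathcal G)$ depends on $(\eta_0,\omega_{2i+2})$. Put $\Lambda_i=\Lambda_i^-+\Lambda_{i-1}^+$.

Given $\eta_0$, the $\Lambda_i^+$ are independent and centered. Also $w_i-w_{i+1}\preceq|\gamma|$ within a window. Summation by parts and the Marcinkiewicz–Zygmund inequality therefore give
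$$\sum_{i=i_0}^{i_0+l}w_i\big(\mathsf E(Y_i|\mathcal G)-\Lambda_i\big)=\sum_{i=i_0}^{i_0+l}w_i(\Lambda_i^+-\Lambda_{i-1}^+)\preceq1+|\gamma|\sqrt{n_1}\le2.\tag{3.6}$$

Given $\eta_0$, the variables $\bar V^{1/2}\zeta_i+\Lambda_i$ are independent and centered. Their conditional variances $\bar V+\mathsf E(\Lambda_i^2|\eta_0)$ form a stationary 1-dependent sequence. All the variables $Y_i-\mathsf E(Y_i|\mathcal G)$ and $\Lambda_i$ are mutually orthogonal. Computing $\lim_l l^{-1}\mathsf E(Y_1+\dots+Y_l)^2$ in two ways, we obtain
$$\bar V+\mathsf E\Lambda_0^2=\mathsf EY_0^2+2\mathsf EY_0Y_1=2m\sigma^2+O(e^{-K/C}).$$

By (3.4) we may thus apply Lemma 4.1 again, now conditionally on $\eta_0$, to $w_i(\bar V^{1/2}\zeta_i+\Lambda_i)$, with $s_i=w_i\sigma\sqrt{2m}$. It gives i.i.d. standard normal variables $\zeta_i'$, independent of $\eta_0$. Using independent randomness, extend them to a white noise with $W((0,1]\times B_i)=\sqrt{2m}\,\zeta'_i$. Together with (3.5) and (3.6), this proves Proposition 3.1. ∎

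We now define the coupling of Theorem 2.1. At time zero, the exponential inequality of Komlós, Major and Tusnády (1976) provides $\mathbb B$ with
$$\sup_{|x|\le n^3}|h(0,x)-\sqrt\chi\,\mathbb B(x)|\preceq1.\tag{3.7}$$
Let $\mathcal H_k$ be generated by $\eta_0$, $\mathbb B$, and the clocks and white noise up to the integer time $k$. Given $\mathcal H_k$, sample the clocks and white noise on $(k,k+1]$ from their conditional law in Proposition 3.1, with $\eta_k$ in place of $\eta_0$.

The new clocks, taken alone, are independent of $\mathcal H_k$, and so is the new noise. Hence $(\eta_t)$ is the stationary particle system and $W$ is a white noise independent of $\mathcal H_0$. Since $\eta_k$ has law $\nu_\rho$, (3.3) holds in every slice $(k,k+1]$. Stochastic integrals against $W$ refer to the filtration generated at time $s$ by $\mathcal H_{\lfloor s\rfloor}$ and by $W$ up to time $s$.

### 3.4. An approximate heat equation

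Fix integers $0\le t_0\le n$ and $|x_0|\le2n^3$. In this section and the next we move the origin to $(t_0,x_0)$ and subtract a constant from $h$, so that $h(0,0)=0$. The position of the grid of blocks plays no role. Put
$$\mathcal R=\{(s,y):0\le s\le T,\ |y-vs|\le L\},$$
and define $\mathcal R'$ in the same way with $3L$ in place of $L$. For $\mu\in\{0,\lambda\}$ let
$$U(s,y)=e_\mu(h(s,y)-\kappa s),\qquad Z=1+\mu U.$$
Consider the condition
$$1/2\le Z\le2\quad\text{on }\mathcal R'\quad\text{w.o.p.}\tag{3.8}$$
It is trivial for $\mu=0$, and we shall deduce it for $\mu=\lambda$. Under (3.8), w.o.p. $U$ satisfies (3.2) on $\mathcal R'$, and $|U|\le n^2$ there.

Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $[-1,1]$. Put $\tilde g_r(z)=g_r(z)\vartheta((z-vr)/L)$. For $r\le T$, the Gaussian exponent is at least $K^2/C$ wherever $\tilde g_r\ne g_r$. So the errors caused below by this cutoff are $O(e^{-K})$.

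For $(t,x)\in\mathcal R$ with $t>0$, put $t'=\max(\lfloor t\rfloor-1,0)$ and
$$G(s,y)=\int_y^{y+1}\tilde g_{t-s}(x-z)\,dz,\qquad\mathcal M(t,x)=\sum_{y,\pm}\int_0^{t'}G(s,y)Z(s-,y)\,e_\mu(\pm1)\,d\tilde N_y^\pm(s).$$

**Lemma 3.1.** *Under (3.8), the difference $U(t,x)-\tilde g_t*U(0,\cdot)(x)-\mathcal M(t,x)$ is $\preceq1$ if $\mu=\lambda$, and $\preceq T^{1/4}$ if $\mu=0$.*

*Proof.* Let
$$\mathcal Af(y)=(D-v/2)[f(y+1)-f(y)]+(D+v/2)[f(y-1)-f(y)],$$
and let $\mathcal A^*$ be its adjoint. By Lemma 4.3, the drift of $U(s,y)$ is
$$\mathcal AU(s,y)+P_1(s,y)-P_1(s,y+1)+P_2(s,y),\qquad P_l(s,y)=Z(s,y-R)\,\tau_{y-R}f_l(\eta_s).\tag{3.9}$$
Apply Dynkin's formula on $[0,t']$ to $\sum_yG(s,y)U(s,y)$. The initial value is $\tilde g_t*U(0,\cdot)(x)$. By (3.2), the final value differs from $U(t,x)$ by $\preceq1$. The martingale part is $\mathcal M(t,x)$. The remaining term is
$$\int_0^{t'}\sum_y\big\{\epsilon(s,y)U(s,y)+[G(s,y)-G(s,y-1)]P_1(s,y)+G(s,y)P_2(s,y)\big\}\,ds,$$
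where $\epsilon=\partial_sG+\mathcal A^*G$. In this integral $t-s\ge1$.

The function $g_{t-s}(x-z)$ is annihilated by $\partial_s+D\partial_z^2+v\partial_z$. With $y_s=x-v(t-s)$, Taylor's formula therefore gives
$$\sum_y|\epsilon(s,y)|(1+|y-y_s|)^{1/2}\le C(t-s)^{-5/4},\qquad\Big|\sum_y\epsilon(s,y)\Big|\le Ce^{-K}.$$
Subtracting $U(s,y_s)$ from $U(s,y)$ and using (3.2), we find that the term with $\epsilon$ is $\preceq1$.

For the other two terms, split the time interval into the pieces $S\le t-s<2S$, where $S=1,2,4,\dots$ and $S\le T$. On such a piece, $G$ and $S^{1/2}[G(s,y)-G(s,y-1)]$, shifted by $R$ and divided by a constant, are admissible in Lemma 4.4. That lemma and the bounds of Lemma 4.3 give the following estimates.

- The term with $P_1$ is $\preceq S^{-1/2}(S^{1/2}+S^{1/4})\le2$.
- For $\mu=\lambda$, the term with $P_2$ is $\preceq\delta^2S^{1/2}+\delta S^{1/4}\le2$.
- For $\mu=0$, the term with $P_2$ is $\preceq\delta S^{1/2}+\delta S^{1/4}\le2T^{1/4}$.

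There are at most $K$ pieces, so the lemma follows. ∎

Apply Lemma 3.1 with $\mu=0$ at the points $(t,vt)$, for integers $1\le t\le T$. The initial term is $\preceq T^{1/4}$ by (3.2). Also $\mathcal M\preceq T^{1/4}$ by Lemma 4.2(i). Using (3.2) once more, we obtain
$$\sup_{\mathcal R'}|h(s,y)-\kappa s|\preceq T^{1/4}.$$
Since $|\lambda|T^{1/4}\le CK^{-A}$, condition (3.8) holds for $\mu=\lambda$ if $A$ is large. From now on $\mu=\lambda$.

### 3.5. Approximation over one period

**Proposition 3.2.** *Let $H^{t_0}$ be the solution driven by $W$ and started at time $t_0$ from $h(t_0,\cdot)$. With probability at least $1-Ce^{-q/C}$, we have $|H^{t_0}(t,x)-h(t,x)|\le K^C$ for all integers $t\in[t_0,t_0+T]$ and all real $|x|\le n^3$, in the original coordinates.*

*Proof.* We work in the coordinates of Section 3.4. By a union bound over $x_0$ and $t$, it suffices to treat one integer $1\le t\le T$ and the interval $|x-vt|\le1$.

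On the cell $\mathcal C_{k,i}=(k,k+1]\times B_i$, let $\bar Z=\bar Z_{k,i}$ be the minimum of $2$ and the value of $Z(k,\cdot)$ at the left end of $B_i$. This field is bounded and predictable. By (3.2) and (3.8), $Z-\bar Z\preceq|\gamma|$ on the cells whose closures lie in $\mathcal R'$. Define
$$U^*(t,x)=g_t*U(0,\cdot)(x)+\sigma\int_0^t\!\!\int g_{t-s}(x-z)\bar Z(s,z)\,W(ds,dz).$$

Let $\mathcal E$ be the event that $|\lambda h(0,z)|\le1+|z|/\sqrt T$ for all integers $z$. Since $\lambda^2\sqrt T\le1/K$, Hoeffding's inequality shows that $\mathcal E$ holds w.o.p. On $\mathcal E$ we have $Z(0,z)\le Ce^{|z|/\sqrt T}$ and $|U(0,z)|\le C(1+|z|)e^{|z|/\sqrt T}$.

*Step 1.* We show that, for each $(t,x)\in\mathcal R$,
$$U(t,x)-U^*(t,x)\preceq1.\tag{3.10}$$
On $\mathcal E$ the cutoff in the initial term is negligible. By Lemma 3.1, it remains to compare $\mathcal M(t,x)$ with the stochastic integral in $U^*$.

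For $k<t'$, let $\bar G=\bar G_{k,i}$ be the average of $\tilde g_{t-s}(x-z)$ over $\mathcal C_{k,i}$. Put $\bar G=0$ on later cells. The Poincaré inequality on each cell gives
$$\int_0^t\!\!\int(g_{t-s}(x-z)-\bar G)^2\,dz\,ds\le C+Cm^2\int_1^\infty r^{-3/2}dr\le Cm^2.$$
By Jensen's inequality the same bound holds for $\int_0^{t'}\sum_y(G-\bar G)^2ds$. Moreover, $Ze_\mu(\pm1)\mp\bar Z\preceq|\gamma|$, and $\gamma^2\iint\bar G^2\le C\gamma^2\sqrt T\le1$.

By Lemma 4.2(i) and (ii), the difference between $\mathcal M(t,x)$ and the stochastic integral is therefore $\sum_{k<t'}d_k$, up to an error $\preceq1$, where
$$d_k=\sum_i\bar G_{k,i}\bar Z_{k,i}\Big(\sum_{y\in B_i}[M_y(k+1)-M_y(k)]-\sigma W(\mathcal C_{k,i})\Big).$$
The $d_k$ are martingale differences for $(\mathcal H_k)$, and $\|d_k\|_2\le C$.

The sequence $(\bar G_{k,i})_i$ is supported in at most $CK$ windows. Its maximum and its total variation are at most $C(t-k)^{-1/2}$. In each of these windows, w.o.p. $\bar Z_{k,i}$ is the weight $w_i$ of the slice $(k,k+1]$ times a factor which is at most $2$ and does not depend on $i$. Summation by parts and (3.3) give $d_k\preceq(t-k)^{-1/2}$. Since $\sum_{k<t'}(t-k)^{-1}\le K$, Lemma 4.2(iii) yields (3.10).

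*Step 2.* Let $\mathcal U$ solve (2.1) with $\mathcal U(0,\cdot)=U(0,\cdot)$. For a predictable field $F$ put
$$\mathcal IF(t,x)=\sigma\int_0^t\!\!\int g_{t-s}(x-z)F(s,z)\,W(ds,dz),\qquad\|F\|_*=\sup_{0<s\le T,\ z}e^{-2|z-vs|/\sqrt T}\|F(s,z)\mathbf 1_{\mathcal E}\|_q.$$
The event $\mathcal E$ is known at time zero. The Burkholder–Davis–Gundy and Minkowski inequalities give
$$\|\mathcal IF\|_*\le C\sqrt q\,T^{1/4}\|F\|_*.\tag{3.11}$$
By (3.1), the operator $\lambda\mathcal I$ has norm at most $1/2$. Picard iteration then shows that $\|\mathcal U\|_*<\infty$. Now
$$\mathcal U-U^*=\lambda\mathcal I(\mathcal U-U^*)+\mathcal I\varrho,\qquad\varrho=1+\lambda U^*-\bar Z=\lambda(U^*-U)+Z-\bar Z.$$

At each point of $\mathcal R$ we have $\varrho\preceq|\gamma|$, by (3.10). At every point, the identity $\varrho=g_s*Z(0,\cdot)+\lambda\mathcal I\bar Z-\bar Z$ gives
$$\|\varrho(s,z)\mathbf 1_{\mathcal E}\|_{2q}\le Ce^{|z-vs|/\sqrt T}.$$
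We use Hölder's inequality on the exceptional event inside $\mathcal R$, and the weight in $\|\cdot\|_*$ outside $\mathcal R$. This gives
$$\|\varrho\|_*\le K^C|\gamma|+Ce^{-K/(Cq)}+Ce^{-K}\le K^C\delta.$$
By (3.11), $\|\mathcal U-U^*\|_*\le K^C$. It follows also that $\|1+\lambda\,\mathcal U\|_*\le K^C$.

*Step 3.* By Step 2, Markov's inequality and (3.10), we have $|\mathcal U(t,vt)-U(t,vt)|\le K^C$ outside an event of probability $Ce^{-q/C}$. It remains to bound oscillations on the interval $|x-vt|\le1$.

For $U(t,\cdot)$ we use (3.2). On $\mathcal E$ we have $|U(0,z)-U(0,z')|\le Ce^{|z|/\sqrt T}$ for $|z-z'|\le2$, so $g_t*U(0,\cdot)$ has oscillation at most $C$. For $x,x'$ in the interval,
$$\int_0^t\!\!\int[g_{t-s}(x-z)-g_{t-s}(x'-z)]^2e^{4|z-vs|/\sqrt T}dz\,ds\le C|x-x'|.$$
So the increments of $\mathcal I(1+\lambda\,\mathcal U)(t,\cdot)\mathbf 1_{\mathcal E}$ have $\mathcal L^q$ norm at most $K^C|x-x'|^{1/2}$. By dyadic chaining, its oscillation has $\mathcal L^q$ norm at most $K^C\sum_l2^{l/q-l/2}$.

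Thus $|\mathcal U-U|\le K^C$ on the whole interval, with the required probability. For large $A$ we have $|\lambda|K^C\le1/4$. Since $Z\ge1/2$, the inverse of $e_\lambda$ has derivative at most $4$ between $U$ and $\mathcal U$. The proposition follows. ∎

### 3.6. Joining the periods

For $0\le i\le n/T$, let $H_i$ be the solution started at time $iT$ from $h(iT,\cdot)$. Let $H_{-1}=H$ be the stationary solution, and put $\mathcal U_i=e_\lambda(H_i-\kappa t)$. We work on the event that (3.7) and the conclusion of Proposition 3.2, for all $t_0=iT$, hold with a common bound $b=K^C$. Then $|H_{i-1}-H_i|\le b$ at time $iT$ on $[-n^3,n^3]$.

We first control the influence of distant points. Let $F_i\ge0$ solve (2.1) from time $iT$ on, with $\lambda F_i$ in place of $1+\lambda\,\mathcal U$, and with
$$F_i(iT,z)=|\mathcal U_{i-1}(iT,z)-\mathcal U_i(iT,z)|\,\mathbf 1_{|z|>n^3}.$$
The quantity $|h(t,z)|$ is at most $|z|+1$ plus the number of rings of one clock. Together with (2.2), this gives $\mathsf EF_i(iT,z)\le Ce^{Cn+|z|}$. The mean of $F_i$ evolves by convolution with $g$. Hence $\mathsf EF_i(t,x)\le e^{-n^4}$ for $iT\le t\le n$ and $|x|\le n$. So we may assume that $F_i\le e^{-n^3}$ at all such integer points.

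Fix integers $0\le t\le n$ and $|x|\le n$, and let $l=\lfloor t/T\rfloor$. Suppose first that $\lambda\ne0$, and put $\mathcal Z_i=1+\lambda\,\mathcal U_i$. The inequality
$$\mathcal Z_{i-1}\le e^{|\lambda|b}\mathcal Z_i+|\lambda|F_i$$
holds everywhere at time $iT$. By linearity and preservation of order, it holds at all later times. The same is true with $\mathcal Z_{i-1}$ and $\mathcal Z_i$ exchanged. Iterating, we obtain at $(t,x)$
$$\mathcal Z_{-1}\le e^{|\lambda|b(l+1)}\big(\mathcal Z_l+|\lambda|(l+1)e^{-n^3}\big),$$
and the same inequality with $\mathcal Z_{-1}$ and $\mathcal Z_l$ exchanged.

We have $|\lambda|b(l+1)\le n^2$. Since $|H_l-h|\le b$, also $\mathcal Z_l\ge e^{-n^2}$ w.o.p. Taking logarithms gives $|H-H_l|\le b(l+1)+1$ at $(t,x)$. If $\lambda=0$, the same bound follows from $|H_{i-1}-H_i|\le b+F_i$.

Thus $|h(t,x)-H(t,x)|\le b(l+2)+1$. Since $l\le1+2K^{4A}\gamma^4t$, Theorem 2.1 follows. ∎

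### 3.7. Almost sure approximation

Let $\gamma=0$, so that $v=\lambda=\kappa=0$ and $T=n$. Choose $\mathbb B$ with $h(0,x)-\sqrt\chi\,\mathbb B(x)=O(\log(2+|x|))$ a.s. For large $k$, construct $W$ on $(2^k,2^{k+1}]$ as in Section 3.3, with $n=2^k$. On the remaining bounded time interval use independent noise.

Let $H$ be the stationary solution. The process $H(\cdot,0)$ is centered and Gaussian, with stationary increments. Its variance is
$$\chi\operatorname{Var}\Big(\int g_t\mathbb B\Big)+\sigma^2\int_0^t\!\!\int g_r(z)^2\,dz\,dr=2\chi\sqrt{Dt/\pi}.$$
So it is the required multiple of $\mathbb B_{1/4}$.

Let $H_k$ now be the solution started at time $2^k$ from $h(2^k,\cdot)$, and put $E_k=(H_k-h)(2^{k+1},\cdot)$. By Proposition 3.2 and the Borel–Cantelli lemma, a.s. for all large $k$ we have $|H_k-h|\le k^C$ at integer times in $[2^k,2^{k+1}]$ and $|x|\le2^{3k}$.

Take an integer $t\in[2^l,2^{l+1})$ and put $i=\lfloor l/4\rfloor$. The difference of two solutions solves the heat equation, so
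$$(H-h)(t,0)=(H_l-h)(t,0)+\sum_{k=i}^{l-1}g_{t-2^{k+1}}*E_k(0)+\int g_{t-2^i}(z)\,(H-h)(2^i,z)\,dz.$$
For $i\le k<l$ we have $2^{3k}\ge t^{3/4}/C$ and $\sup_z\mathsf E|E_k(z)|\le Ct$. Hence the region $|z|>2^{3k}$ contributes at most $Cte^{-\sqrt t/C}$ in $\mathcal L^1$ to the $k$th convolution. By the Borel–Cantelli lemma, the first two terms on the right are $O((\log t)^{C})$ a.s.

With $(H-h)(0,z)$ in place of $(H-h)(2^i,z)$, the last integral is $O(\log t)$ a.s. We bound the cost of this replacement for $H$ and $h$ separately. For $H$ it is a centered normal variable with variance $O(t^{-1/4})$. For $h$, put $G_y=\int_y^{y+1}g_{t-2^i}$. By (1.3), the cost is
$$\sum_yG_yJ_y(2^i)=\sum_yG_yM_y(2^i)+\int_0^{2^i}\sum_y(G_y-G_{y-1})\tau_y\phi(\eta_s)\,ds.$$
The integral is $O(t^{-1/4})$. The martingale has jumps $O(t^{-1/2})$ and predictable variation $O(t^{-1/4})$. By the exponential bound in the proof of Lemma 4.2(i), its modulus exceeds $1$ with probability at most $C\exp(-t^{1/8}/C)$. Another use of the Borel–Cantelli lemma proves Theorem 2.2. ∎

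## 4. Some useful lemmas

We keep the conventions of Section 3. Lemma 4.1 approximates independent variables by normal variables with prescribed, slightly different variances. Lemma 4.2 lists martingale bounds. Lemma 4.3 computes the drift of the transformed height function, and Lemma 4.4 bounds its space–time averages.

**Lemma 4.1.** *Let $n_1\le n$ be a power of two and $1\le b\le K^C$. Let $X_1,\dots,X_{n_1}$ be independent and centered, with $\|X_i\|_K\le b$, and let $s_i\in[1/b,b]$. Suppose that*
$$\Big|\sum_{i\in I}(\mathsf EX_i^2-s_i^2)\Big|\le b|I|^{1/2}$$
*for every dyadic interval $I$. Then, on an enlarged space, there are i.i.d. standard normal variables $\zeta_i$ with $\max_l|\sum_{i\le l}(X_i-s_i\zeta_i)|\preceq1$.*

*Proof.* By Theorem 1 of Sakhanenko (2006), for each $\alpha\ge2$ there are independent $Y_i\sim N(0,\mathsf EX_i^2)$ such that
$$\mathsf P\Big(\max_l\Big|\sum_{i\le l}(X_i-Y_i)\Big|>c_0\alpha x\Big)\le\sum_i\mathsf E|X_i/x|^\alpha\qquad(x>0),$$
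where $c_0$ is an absolute constant. We take $\alpha=K$ and $x=eb$. Couplings can be glued along a common marginal. So it remains to couple $(Y_i)$ with independent $Y_i'\sim N(0,s_i^2)$.

For a dyadic interval $I$ with halves $I_-,I_+$, let $Y_I=\sum_IY_i$ and $V_I=\mathsf EY_I^2$. Put
$$\alpha_I=V_{I_-}/V_I,\qquad\beta_I=[\alpha_I(1-\alpha_I)V_I]^{1/2},$$
with $0/0=0$. Take i.i.d. standard normal variables $z$ and $z_I$. The sequence $(Y_i)$ is generated by setting $Y_I=V_I^{1/2}z$ on the whole interval, and then recursively $Y_{I_-}=\alpha_IY_I+\beta_Iz_I$. Generate $(Y'_i)$ from the same $z,z_I$, with the corresponding primed coefficients.

We have $V'_I\ge|I|/b^2$ and $\beta'_I\ge|I|^{1/2}/(2b)$. Also
$$(\alpha_I-\alpha'_I)V'_I=(V_{I_-}-V'_{I_-})-\alpha_I(V_I-V'_I).$$
Hence $|\alpha_I-\alpha'_I|\le2b^3|I|^{-1/2}$ and $|\beta_I^2-\beta_I'^2|\le3b|I|^{1/2}$. The latter gives $|\beta_I-\beta'_I|\le6b^2$.

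Let $\Gamma(l)=\sum_{i\le l}(Y_i-Y_i')$. Then $\Gamma(0)=0$ and $|\Gamma(n_1)|\le b^2|z|$. At the midpoint of $I=(l_0,l_1]$, the value of $\Gamma$ is
$$(1-\alpha_I)\Gamma(l_0)+\alpha_I\Gamma(l_1)+(\alpha_I-\alpha'_I)Y'_I+(\beta_I-\beta'_I)z_I.$$
The last two terms are centered normal with standard deviation at most $6b^4$. So w.o.p. each of the $\log_2n_1$ levels increases $\max|\Gamma|$ by at most $Cb^4\sqrt K$. ∎

When Lemma 4.1 is applied conditionally, the coupling must depend measurably on the condition. For every value of the condition, take an optimal coupling of the laws of $(X_i)$ and $(s_i\zeta_i)$ for the cost
$$\min\Big\{1,\Big(\max_l\Big|\sum_{i\le l}(x_i-y_i)\Big|-K^C\Big)_+\Big\}.$$
This can be done measurably [Villani (2009), Corollary 5.22]. The $\zeta_i$ then have exactly the standard normal conditional law, whether or not the hypotheses hold.

**Lemma 4.2.** *Let $b>0$ and $b_k\ge1/n$ be constants.*

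(i) *Let $F_x^\pm$ be finitely many predictable processes with $\sup|F_x^\pm(s)|\preceq b$ and $\sum\int(F_x^\pm)^2ds\preceq b^2$. Then $\sum\int F_x^\pm\,d\tilde N_x^\pm\preceq b$.*

(ii) *If $F$ is predictable and $\iint F^2\preceq b^2$, then $\iint F\,dW\preceq b$.*

(iii) *If $d_k$, $k\le n$, are martingale differences with $\|d_k\|_2\le C$ and $d_k\preceq b_k$, then $\sum d_k\preceq(\sum b_k^2)^{1/2}$.*

*Proof.* (i) Let $b'=K^Cb$. Replace each integrand by zero where its modulus exceeds $b'$, and stop when $\sum\int(F_x^\pm)^2$ reaches $b'^2$. W.o.p. this changes nothing. Call the modified integral $I$. The jump rates are bounded, and $e^y-1-y\le y^2$ for $|y|\le1$. So the exponential supermartingale gives $\mathsf Ee^{\pm I/b'}\le C$. Part (ii) is proved in the same way.

(iii) Put $d'_k=d_k\mathbf 1\{|d_k|\le K^Cb_k\}$. Then $d'_k=d_k$ w.o.p., and $\mathsf E|d_k-d'_k|\le Ce^{-K/C}$. So w.o.p. the conditional means of the $d'_k$ are at most $n^{-2}$ in modulus. Apply Azuma's inequality to the conditionally centered $d'_k$. ∎

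For a local function $f$ write
$$[f]=\sup_{|u-\rho|\le\delta}|\mathsf E_uf|.$$

**Lemma 4.3.** *Let $\mu\in\{0,\lambda\}$. The drift of $U(s,y)$ has the form (3.9), where $f_1,f_2$ depend only on the sites $1,\dots,2R$ and satisfy*
$$\|f_1\|_\infty\le C,\qquad[f_1]\le C\delta^2,\qquad\|f_2\|_\infty\le C\delta,\qquad[f_2]\le C\delta^3.$$
*If $\mu=\lambda$, then $[f_2]\le C\delta^4$.*

*Proof.* Put $\Phi(u)=\mathsf E_u\phi$ and $\psi=\phi-\Phi(\rho)-D\bar\eta(0)$. We omit the time variable. A jump across $y$ changes $U(y)$ by $Z(y)e_\mu(\pm1)$. By (1.4),
$$U(y-1)-U(y)=Z(y)e_\mu(\bar\eta(y)),\qquad U(y+1)-U(y)=Z(y)e_\mu(-\bar\eta(y+1)).$$
So the drift equals $\mathcal AU(y)+Z(y)\tau_y\psi-Z(y+1)\tau_{y+1}\psi+Z(y)\tau_yF$, where
$$\begin{aligned}F={}&\big\{r_0^+e_\mu(1)+r_0^-e_\mu(-1)\big\}-\kappa-\big\{(D-v/2)e_\mu(-\bar\eta(1))+(D+v/2)e_\mu(\bar\eta(0))\big\}\\&+\big\{e^{-\mu\bar\eta(1)}\tau_1\psi-\psi\big\}.\end{aligned}\tag{4.1}$$
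By (1.3), $F$ vanishes when $\gamma=0$. Hence $\|F\|_\infty\le C|\gamma|$.

Let $\Xi=\exp\{-\mu\sum_{-R<z\le0}\bar\eta(z)\}$, so that $Z(y)=Z(y-R)\tau_y\Xi$. Then (3.9) and the uniform bounds hold with $f_1=\tau_R(\Xi\psi)$ and $f_2=\tau_R(\Xi F)$.

We turn to the means. Let $u_\theta=e^\theta/(1+e^\theta)$. Fix $u=u_{\theta_0}$ with $|u-\rho|\le\delta$, and put $u'=u_{\theta_0-\mu}$. Write $\langle\cdot\rangle$ for the average over $\theta$ between $\theta_0-\mu$ and $\theta_0$, and put $a=\langle u_\theta\rangle-\rho=O(\delta)$. For $\mu=0$, all formulas are understood by continuity.

Weighting one site by $e^{-\mu\bar\eta}$ changes its density from $u$ to $u'$, with normalizing constant $e^{-\mu a}$. Thus
$$\mathsf E_uf_1=e^{-\mu aR}\,\mathsf E'\psi,\qquad\mathsf E_uf_2=e^{-\mu aR}\,\mathsf E'F,$$
where $\mathsf E'$ refers to the product measure with density $u'$ at the sites $z\le0$ and density $u$ at the sites $z>0$.

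Apply $\mathsf E'$ to the translates of (1.3). The left side has mean zero at every bond except $0$. So $\mathsf E'\tau_y\phi$ is constant for $y\le0$ and constant for $y\ge1$. Letting $y\to\pm\infty$ identifies the two constants, and we obtain
$$\mathsf E'\phi=\Phi(u'),\qquad(u-u')\,\mathsf E'c=\Phi(u)-\Phi(u').$$
These identities hold for any two densities, so $\Phi'(u)=D(u)$. Consequently
$$\mathsf E'\psi=\Phi(u')-\Phi(\rho)-D\cdot(u'-\rho)=O(\delta^2).$$
This proves the bound on $[f_1]$.

Now consider the three braces in (4.1). Since $u(1-u')=e^\mu u'(1-u)$, the first has mean
$$\frac{2\gamma(u-u')\mathsf E'c}{\mu}=\frac{2\gamma[\Phi(u)-\Phi(u')]}{\mu}=\langle j(u_\theta)\rangle.$$
We have $\langle(u_\theta-\rho)^2\rangle=a^2+\chi^2\mu^2/12+O(\delta^3)$, and $j'''=O(\delta)$. By Taylor's formula,
$$\langle j(u_\theta)\rangle=j(\rho)+va+D\lambda(a^2+\chi^2\mu^2/12)+O(\delta^4).$$
The second brace has mean
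$$(D-v/2)e_\mu(-a)+(D+v/2)e_\mu(a)=va+D\mu a^2+O(\delta^4).$$
The third has mean $(e^{-\mu a}-1)\mathsf E'\psi=O(\delta^4)$. By the definition of $\kappa$,
$$\mathsf E'F=D\cdot(\lambda-\mu)a^2+D\chi^2\lambda(\mu^2-\lambda^2)/12+O(\delta^4).$$
This gives both bounds on $[f_2]$. ∎

**Lemma 4.4.** *Assume (3.8), and let $1\le S\le T$. Let $\varphi(s,y)$ be deterministic and piecewise continuous in $s$. Suppose that it is supported in $\mathcal R'$ and in a time interval of length $S$, with $\sum_y|\varphi(s,y)|\le1$ and $|\varphi|\le S^{-1/2}$. If $f$ depends only on the sites $1,\dots,2R$, then*
$$\mathcal B(f):=\int\sum_y\varphi(s,y)Z(s,y)\,\tau_yf(\eta_s)\,ds\ \preceq\ [f]\,\delta^{-2}S^{1/2}+\|f\|_\infty S^{1/4}.$$

*Proof.* *Step 1.* Let $1\le\ell\le\sqrt S$. Consider first a function of the form
$$p=\sum_{1\le z\le C\ell}(\eta(z)-\eta(z+1))\,Q_z,\tag{4.2}$$
where $Q_z$ is local and does not depend on $\eta(z),\eta(z+1)$. Suppose that the supremum of $|\tau_yQ_z(\eta_s)|$ over $z$ and $(s,y)\in\mathcal R'$ is $\preceq b$. We claim that
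$$\mathcal B(p)\preceq b\,\ell\,S^{1/4}.\tag{4.3}$$

Put $\pi_z=c_z(\eta(z)-\eta(z+1))$. Then $\mathcal B(p)=\sum_z\int F_z\pi_z\,ds$, where
$$F_z(s)=c_z(\eta_s)^{-1}\sum_{y:\,1\le z-y\le C\ell}\varphi(s,y)Z(s,y)\,\tau_yQ_{z-y}(\eta_s).$$
We have $\sup|F_z|\preceq b\ell S^{-1/2}$ and $\sup_s\sum_z|F_z|\preceq b\ell$. Hence $\sum_z\int F_z^2ds\preceq b^2\ell^2S^{1/2}$.

A jump across $z$ changes the height only at $z$. Since $y\ne z$ in the sum, $F_z$ does not change at such a jump. So the integral $\sum_z\int F_z\,dJ_z$ is the same whether left or right limits of $F_z$ are used.

The drift of $J_z$ is $\pi_z+\gamma|\pi_z|$. Lemma 4.2(i) gives
$$\sum_z\int F_z\,dJ_z-\sum_z\int F_z(\pi_z+\gamma|\pi_z|)\,ds\preceq b\ell S^{1/4}.$$
Now reverse time on $[0,T]$. The currents and $\gamma$ change sign. The ratio $Z(s,y)/Z(T,vT)$ is a function of $(\eta_r)_{s\le r\le T}$, so $F_z/Z(T,vT)$ is adapted to the reversed process. By (3.8), the factor $Z(T,vT)$ lies in $[1/2,2]$ w.o.p. Lemma 4.2(i) for the reversed process therefore gives
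$$-\sum_z\int F_z\,dJ_z-\sum_z\int F_z(\pi_z-\gamma|\pi_z|)\,ds\preceq b\ell S^{1/4}.$$
Adding the two estimates proves (4.3).

*Step 2.* For $1\le k\le2R$, let $\Pi_k^\ell$ be the product over $i=1,\dots,k$ of the averages of $\bar\eta$ on $((i-1)\ell,i\ell]$. By (3.2), all relevant translates of such an average are $\preceq\ell^{-1/2}$, uniformly in time.

Pass from $\Pi_k^\ell$ to $\Pi_k^{2\ell}$ by changing one factor at a time, in the order $i=k,k-1,\dots,1$. The difference of the two versions of the $i$th factor is a sum of the terms $\eta(z)-\eta(z+1)$, $(i-1)\ell<z<2i\ell$, with coefficients in $[-1,1]$. At that stage, the other factors involve no site of $((i-1)\ell,2i\ell]$.

Thus $\Pi_k^\ell-\Pi_k^{2\ell}$ has the form (4.2), with $b=\ell^{(1-k)/2}$. By (4.3),
$$\mathcal B(\Pi_k^\ell-\Pi_k^{2\ell})\preceq\ell^{(3-k)/2}S^{1/4}.$$
Sum this over the powers of two $\ell\le\sqrt S$. At the next power of two use the direct bound $\mathcal B(\Pi_k^\ell)\preceq S\ell^{-k/2}$. We obtain
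$$\mathcal B(\Pi_k^1)\preceq S^{1-k/4}+S^{1/4}.\tag{4.4}$$
This also holds for $k=0$, with $\Pi_0^1=1$.

*Step 3.* Expand $f=\sum_I\hat f_I\prod_{z\in I}\bar\eta(z)$ over the subsets $I$ of $\{1,\dots,2R\}$. Then $|\hat f_I|\le C\|f\|_\infty$. Moving one element of $I$ to a vacant site immediately to its left changes the product by a function of the form (4.2), with $\ell=b=1$. A bounded number of such moves turns $I$ into $\{1,\dots,|I|\}$. Hence
$$\mathcal B(f)-\sum_ka_k\mathcal B(\Pi_k^1)\preceq\|f\|_\infty S^{1/4},\qquad a_k=\sum_{|I|=k}\hat f_I.$$

By (4.4), the terms with $k\ge3$ are $\preceq\|f\|_\infty S^{1/4}$. The polynomial $\mathsf E_uf=\sum_ka_k(u-\rho)^k$ has degree at most $2R$, so $|a_k|\le C[f]\delta^{-k}$. Since $\delta S^{1/4}\le1$, each term with $k\le2$ is
$$\preceq[f]\,\delta^{-k}S^{1-k/4}\le[f]\,\delta^{-2}S^{1/2}.$$
This completes the proof. ∎
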